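\documentclass[12pt]{article}

\usepackage{amsfonts}
\usepackage{amsmath}
\usepackage{amsthm}

\newtheorem{main}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{question}[lemma]{Question}

\newcommand{\eps}{\varepsilon}
\newcommand{\GG}{\mathcal G}
\newcommand{\FF}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ev}{\mathbf E}
\newcommand{\pr}{\mathbf P}
\newcommand{\Sym}{\operatorname{Sym}}

\begin{document}

\title{Two random elements and dimension in groups\\ acting on rooted trees}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Ab\'ert and Vir\'ag proved that three random $p$-adic automorphisms
of a rooted tree almost surely generate a subgroup of full Hausdorff
dimension. We give a short elementary proof that compares subtrees
two at a time. It needs only two generators, as they conjectured,
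and it improves the error term from exponential to polynomial in the
depth. We also give a direct proof of their answer to Tur\'an's
question on the order of a random element.
\end{abstract}

\section{Introduction}

Fix a prime $p$, and let $\Gamma_n$ be the $n$-fold iterated wreath
product of the cyclic group $C_p$, acting on the rooted $p$-ary tree
of depth $n$. This is a Sylow $p$-subgroup of $\Sym(p^n)$, and
$$\log_p|\Gamma_n|=1+p+\dots+p^{n-1}.$$
The inverse limit $\Gamma$ of these groups is the group of $p$-adic
automorphisms of the infinite tree. For $G\subseteq\Gamma$ write $G_n$
for its image in $\Gamma_n$. By \cite{Ab,BS}, the Hausdorff dimension
of the closure of a subgroup $G$ is the lower limit of the densities
$$\gamma_n(G)=\log|G_n|\,/\log|\Gamma_n|.$$
Random elements are always independent and uniform (Haar) distributed.

The main theorem of Ab\'ert and Vir\'ag
\cite[Theorems 3 and 7.2]{AV} concerns three random elements. In
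$\Gamma_n$ they generate a subgroup of order greater than
$|\Gamma_n|^{1-\eps}$ with probability tending to $1$, for each
$\eps>0$. In $\Gamma$ they almost surely generate a subgroup with
$1$-dimensional closure. We prove the following stronger statements.

\begin{main}\label{finite}
There is a constant $C=C(p)$ such that for all large $n$, with
probability at least $1-n^{-2}$, the subgroup $G$ generated by two
random elements of $\Gamma_n$ satisfies
$$\log_p|\Gamma_n:G|\le n^C.$$
\end{main}

\begin{main}\label{infinite}
Let $G$ be generated by two random elements of $\Gamma$. Almost surely
$\gamma_n(G)\ge 1-n^Cp^{1-n}$ for all large $n$. In particular, the
closure of $G$ has Hausdorff dimension $1$.
\end{main}

Adding generators can only enlarge $G$, so both results hold for three
elements. The version for random liftings of fixed elements
\cite[Proposition 7.1]{AV} also follows; see Corollary \ref{lifts}.

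The dimension statement in Theorem \ref{infinite} is Conjecture 7.3 of
\cite{AV}, and we know of no earlier proof. Glasner \cite{Gl} used the
three-element theorem to show that two random elements give positive
dimension, as does every noncyclic subgroup of the group they
generate. Particular $2$-generated groups of dimension $1$ were
constructed by Siegenthaler \cite{Si} for $p=2$, and by
Fari\~na-Asategui, Garaialde Oca\~na and Uria-Albizuri \cite{FGU} for
all $p$.

Both our proof and the original one cut the tree at a low level and
look for elements that act on just one of the subtrees below the cut.
In \cite{AV} such an element is a high power of a word whose behavior
is controlled on all subtrees at once. This takes the third generator,
several independence lemmas for the homology of Schreier graphs, a
theorem on fixed points of words, and tail bounds for a branching
random walk.

We only ask for an element that is trivial on \emph{one} given subtree
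and acts near the top of another. A single edge of the Schreier graph
supplies the randomness needed for this. Commutators then combine the
elements found for different pairs. Each commutator halves the number
of elements to be combined and costs only three levels of the tree.

Some of the ingredients are borrowed. Viewing a vertex stabilizer as
the fundamental group of a randomly labeled Schreier graph comes from
\cite[Section 3]{AV}. Edges traversed exactly once are used as a
source of independence there and in \cite{Gl}. Lemma \ref{normal}(a)
is the double commutator argument from the theory of branch groups
\cite{Gr}. Passing from pairs of factors to a whole direct product by
commutators is familiar from the study of subdirect products; see
Bridson and Miller \cite{BM}. All the lemmas we use are proved below.

The other theorem of \cite{AV} on the statistics of $\Gamma_n$ answers
a question of Tur\'an and confirms a conjecture of P\'alfy and Szalay
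\cite{PS}. Our proof of Theorem \ref{finite} has no need of it, but
it too can be proved without branching random walks.

\begin{main}[Ab\'ert and Vir\'ag]\label{turan}
Let $p^{K_n}$ be the order of a random element of $\Gamma_n$. Then
$K_n/n$ converges in probability to the root $\alpha\in(0,1)$ of
$\alpha(1-\alpha)^{1/\alpha-1}=1-1/p$.
\end{main}

Sections \ref{s:graphs} and \ref{s:normal} contain the preliminary
lemmas, on random labels and on normal subgroups. Section
\ref{s:pairs} treats a pair of subtrees, and Section \ref{s:whole}
deduces Theorems \ref{finite} and \ref{infinite}. Theorem \ref{turan}
is proved in Section \ref{s:orders}, which can be read on its own.

\section{Schreier graphs with random labels}\label{s:graphs}

Here we fix notation and show that the orbits of two random elements
are long.

Groups act on the right. Let $n=m+r$. An element $g\in\Gamma_n$
consists of its image in $\Gamma_m$ and its {\bf sections}
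$g|_x\in\Gamma_r$, which describe its action below the vertices $x$ of
level $m$. They satisfy
$$(gh)|_x=g|_x\,h|_{x^g}.$$
If $g$ is random, then its image and its $p^m$ sections are
independent and uniform.

An element of $\Gamma_r$ is also given by a cyclic shift, that is, an
element of $\FF_p$, at each vertex of the levels $0,\dots,r-1$. Adding
the shifts along each level gives the abelianization map
$$\eps:\Gamma_r\longrightarrow\Gamma_r/\Gamma_r'=\FF_p^r.$$
So $\Gamma_r$ has $(p^r-1)/(p-1)$ maximal subgroups, and each is the
kernel of a homomorphism onto $\FF_p$. Let $S_t\subseteq\Gamma_r$ be
the pointwise stabilizer of level $t$. It has index $|\Gamma_t|$, and
the first $t$ coordinates of $\eps$ vanish on it.

Given $g_1,g_2\in\Gamma_n$, the free group $F$ on two letters acts on
the tree by substitution. The {\bf Schreier graph} $\GG_m$ has level
$m$ as its vertex set, with an edge $(x,i)$ from $x$ to $x^{g_i}$ for
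each $x$ and each $i\in\{1,2\}$. We give this edge the {\bf label}
$g_i|_x$. A word $w$ traces a path from every vertex $x$, and $w|_x$
is the product of the labels along it. A label is inverted when its
edge is traversed backwards.

The stabilizer $F_x$ is the fundamental group of $\GG_m$ at $x$. If
the orbit of $x$ has size $\ell$, then the component of $x$ has
$2\ell$ edges, so $F_x$ has rank $\ell+1$. For random $g_1,g_2$,
conditioning on their action on level $m$ fixes the graph and leaves
the labels independent and uniform.

\begin{lemma}[Generation]\label{gen}
Label the edges of a finite connected graph by random elements of
$\Gamma_r$. Suppose its fundamental group $\pi$ has rank $b$, and let
$L\subseteq\pi$ be a fixed subgroup of index at most $D$. Consider the
homomorphism $\pi\to\Gamma_r$ that multiplies labels along loops. The
probability that it does not map $L$ onto $\Gamma_r$ is at most
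$$D\,p^{-b}\,\frac{p^r-1}{p-1}.$$
\end{lemma}

\begin{proof}
Fix a homomorphism $\chi$ from $\Gamma_r$ onto $\FF_p$, and a spanning
tree. Each of the $b$ edges outside the tree occurs once in its own
fundamental loop and in no other. Hence the composite
$\pi\to\Gamma_r\to\FF_p$ is uniform among the $p^b$ homomorphisms
$\pi\to\FF_p$. Those that vanish on $L$ factor through an abelian
quotient of order at most $D$, so there are at most $D$ of them. Thus
$L$ maps into $\ker\chi$ with probability at most $Dp^{-b}$. Now sum
over the maximal subgroups of $\Gamma_r$.
\end{proof}

\begin{lemma}[Long orbits]\label{orbits}
The probability that two random elements generate a group with an
orbit of size at most $s$ on level $m$ is at most $s^2(3/4)^m$.
\end{lemma}

\begin{proof}
Let $Z_i$ be the sum of $|O|^{-2}$ over the orbits $O$ on level $i$.
Condition on the action on level $i$, and let $x$ lie in an orbit $O$
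of size $\ell$. If $F_x$ moves the children of $x$, then the children
of the vertices in $O$ form one orbit of size $p\ell$. Otherwise they
form $p$ orbits of size $\ell$. By Lemma \ref{gen} with $r=D=1$, the
second case has probability at most $p^{-\ell-1}\le p^{-2}$. Therefore
$$\ev Z_{i+1}\le(p^{-2}+p\cdot p^{-2})\,\ev Z_i\le\tfrac34\,\ev Z_i.$$
Since $Z_0=1$, the claim follows from Markov's inequality.
\end{proof}

\section{Normal subgroups}\label{s:normal}

A normal subgroup of $\Gamma_r$ that moves a vertex near the root is
large, and so is its derived subgroup. The next lemma makes this
precise. Recall that $S_t$ is the direct product of $p^t$ copies of
$\Gamma_{r-t}$, one below each vertex of level $t$.

\begin{lemma}\label{normal}
Let $1\le t\le r$.
\begin{itemize}
\item[\rm(a)] A normal subgroup $N$ of $\Gamma_r$ that is not
contained in $S_t$ contains $S_t'$.
\item[\rm(b)] We have $\log_p|\Gamma_r:S_t'|\le rp^t$.
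\item[\rm(c)] If $t+3\le r$, then $S_t''\supseteq S_{t+3}'$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Let $x$ be a vertex of level $t$. Since $\Gamma_r$ is transitive
on this level and $N$ is normal, some $g\in N$ moves $x$. Let $a,b$ be
supported below $x$. Then $[g,a]=(a^{-1})^ga$, and the factor
$(a^{-1})^g$ is supported below $x^g$, so it commutes with $a$ and
$b$. Hence $[a,b]=[[g,a],b]\in N$. Such commutators generate $S_t'$.

(b) The left side equals $\log_p|\Gamma_t|+(r-t)p^t$, and
$\log_p|\Gamma_t|\le p^t$.

(c) For each $h\in\Gamma_2$, the group $\Gamma_3'$ contains the element
that fixes level $1$ and has sections $(h^{-1},h,1,\dots,1)$. As
$\Gamma_2$ is not abelian, $\Gamma_3''\ne1$. So the normal subgroup
$S_t''$ is not contained in $S_{t+3}$, and (a) applies.
\end{proof}

\section{Pairs of subtrees}\label{s:pairs}

In this section we show that a random group acts almost independently
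on any two subtrees. We begin with a fact that holds for every choice
of $g_1,g_2$.

\begin{lemma}[A separating edge]\label{edge}
Let $u\ne v$ be vertices of level $m$. After possibly interchanging
$u$ and $v$, there are a word $w\in F_u\cap F_v$ and an edge $e$ of
$\GG_m$ such that the path of $w$ from $u$ traverses $e$ exactly once,
while the path of $w$ from $v$ avoids $e$.
\end{lemma}

\begin{proof}
Let $z$ be the last common ancestor of $u$ and $v$, and consider its
component in the Schreier graph of its own level. A spanning tree of
this component misses at least two edges $f_1,f_2$. Let
$\sigma_1,\sigma_2\in F_z$ be the words read along their fundamental
loops. Both act on the children of $z$ as elements of $C_p$. If
$\sigma_1$ acts trivially, put $\sigma=\sigma_1$ and $f=f_1$.
Otherwise put $\sigma=\sigma_2\sigma_1^i$, with $i$ chosen so that
$\sigma$ acts trivially, and $f=f_2$. In either case $\sigma$ fixes
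the children of $z$, and its path from $z$ traverses $f$ exactly once.

Let $x$ be a descendant of $z$ at level $m$. The path of $\sigma$ from
$x$ projects to the path from $z$, so exactly one of its steps uses an
edge lying over $f$. Call this edge $e(x)$. The step occurs at the
same position in $\sigma$ for all $x$, so the map $x\mapsto e(x)$ is
injective.

The vertices $u$ and $v$ lie below different children of $z$, and
therefore in different cycles of $\sigma$. We may assume that the
length $q$ of the cycle of $u$ is at least that of the cycle of $v$.
Both lengths are powers of $p$, so $w=\sigma^q$ fixes $u$ and $v$. The
edge $e=e(u)$ is as required.
\end{proof}

From now until the end of the proof of Theorem \ref{finite}, let
$G=\langle g_1,g_2\rangle\subseteq\Gamma_n$ and
$$m=\lceil20\log n\rceil,\qquad r=n-m,\qquad j=4m+1+3pm,$$
where the logarithm is natural. We take $n$ so large that $j\le r$.
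Note that $r\le n\le p^m$. For distinct vertices $u,v$ of level $m$,
put
$$P_{uv}=\{(w|_u,\,w|_v):w\in F_u\cap F_v\}
\subseteq\Gamma_r\times\Gamma_r.$$
Call the pair {\bf good} if $P_{uv}$ projects onto both factors and
$$\log_p|\Gamma_r\times\Gamma_r:P_{uv}|\le p^{4m}.$$
This condition is symmetric in $u$ and $v$.

\begin{proposition}[Pairs are good]\label{pairs}
Let $g_1,g_2$ be random. For large $n$, with probability at least
$1-n^{-2}$, all pairs of distinct vertices of level $m$ are good.
\end{proposition}

\begin{proof}
By Lemma \ref{orbits}, all orbits on level $m$ have size at least
$2n$, except with probability at most $4n^2(3/4)^m\le4n^{-3}$.
Condition on an action on level $m$ with this property. Fix a pair
$u,v$, and take $w$ and $e$ from Lemma \ref{edge}.

Let $B\subseteq F_v$ be the fundamental group at $v$ of $\GG_m$ with
$e$ deleted. It contains $w$. Some closed path traverses $e$ exactly
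once, so deleting $e$ does not disconnect a component. Hence $B$ has
rank at least $2n$. For $\rho\in F_u$, let $c(\rho)\in\FF_p$ be the
signed number of times that the path of $\rho$ from $u$ traverses $e$.
Then $c$ is a homomorphism, $c(w)=\pm1$, and
$$L=\{\rho\in B\cap F_u:c(\rho)=0\}$$
has index at most $p^{m+1}$ in $B$. None of these objects depends on
the labels.

Apply Lemma \ref{gen} to $L\subseteq B$, and to the subgroup
$F_u\cap F_v$ of $F_u$, which has index at most $p^m$. Since $m+r=n$,
each of the events
$$L|_v=\Gamma_r,\qquad (F_u\cap F_v)|_u=\Gamma_r$$
fails with probability at most $p^{m+1}p^{r-2n}=p^{1-n}$. When both
hold, $P_{uv}$ projects onto both factors.

Now reveal all labels except the label $y$ of $e$. This determines the
sections at $v$ of all elements of $B$. If $L|_v=\Gamma_r$, we can
therefore choose $\rho\in L$, without looking at $y$, so that
$(w\rho)|_v=1$. Put $h=(w\rho)|_u$, so that $(h,1)\in P_{uv}$. Since
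$c(w\rho)=\pm1$, we have
$$\eps(h)=\pm\eps(y)+(\text{a function of the revealed labels}).$$
Thus $\eps(h)$ is conditionally uniform in $\FF_p^r$, and
$h\in S_{3m}$ has conditional probability at most $p^{-3m}$.

Suppose that both events above hold and that $h\notin S_{3m}$. The
subgroup $N=\{a:(a,1)\in P_{uv}\}$ is normal in $\Gamma_r$, because
the first projection is onto. Its index in $\Gamma_r$ equals the index
of $P_{uv}$ in $\Gamma_r\times\Gamma_r$, because the second projection
is onto. As $h\in N$, Lemma \ref{normal}(a,b) gives
$\log_p|\Gamma_r:N|\le rp^{3m}\le p^{4m}$. So the pair is good.

There are fewer than $p^{2m}$ pairs. The total probability of failure
is therefore at most
$$4n^{-3}+p^{2m}\left(2p^{1-n}+p^{-3m}\right),$$
which is less than $n^{-2}$ for large $n$.
\end{proof}

\section{From pairs to the whole tree}\label{s:whole}

The rest of the argument is deterministic. Together with Proposition
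\ref{pairs}, the following statement proves Theorem \ref{finite},
since $m$ and $j$ are $O(\log n)$.

\begin{proposition}\label{glue}
If all pairs of distinct vertices of level $m$ are good, then
$\log_p|\Gamma_n:G|\le p^m+p^{2m+j}$.
\end{proposition}

\begin{proof}
Let $H$ be the pointwise stabilizer of level $m$ in $G$. It is a
subgroup of $\Gamma_r^{p^m}$, and $|G:H|\le|\Gamma_m|$. For a set $V$
of vertices of level $m$, let $H_V$ consist of the elements of $H$
whose sections at all vertices of $V$ are trivial. Fix a vertex $u$ of
level $m$. We claim that for $0\le d\le pm$,
\begin{equation}\label{claim}
H_V|_u\supseteq S'_{4m+1+3d}
\qquad\text{whenever $u\notin V$ and $1\le|V|\le2^d$.}
\end{equation}

Let $d=0$ and $V=\{v\}$. The elements of $G$ fixing $u$ and $v$
normalize $H_V$, and their sections at $u$ fill $\Gamma_r$. So
$H_V|_u$ is normal in $\Gamma_r$. The group
$R=\{(g|_u,g|_v):g\in H\}$ has index at most $|\Gamma_m|$ in $P_{uv}$,
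and $R\cap(\Gamma_r\times1)=H_V|_u\times1$. Therefore
$$\log_p|\Gamma_r:H_V|_u|\le\log_p|\Gamma_r\times\Gamma_r:R|
\le p^m+p^{4m}<\log_p|\Gamma_{4m+1}|.$$
It follows that $H_V|_u$ is not contained in $S_{4m+1}$, and Lemma
\ref{normal}(a) gives \eqref{claim}.

To pass from $d$ to $d+1$, write $V=V_1\cup V_2$ with
$1\le|V_i|\le2^d$, and let $t=4m+1+3d$. Commutators in $H$ are
computed coordinatewise, so $H_V\supseteq[H_{V_1},H_{V_2}]$. By Lemma
\ref{normal}(c),
$$H_V|_u\supseteq[S_t',S_t']\supseteq S_{t+3}'.$$
This proves \eqref{claim}.

Since $2^{pm}\ge p^m$, we may take $d=pm$ and let $V$ consist of all
vertices of level $m$ other than $u$. Then $H_V$ is supported below
$u$, and $H_V|_u\supseteq S_j'$. This holds for every $u$, so $G$
contains the direct product of $p^m$ copies of $S_j'$. By Lemma
\ref{normal}(b),
$$\log_p|\Gamma_n:G|\le\log_p|\Gamma_m|+p^m\,rp^j\le p^m+p^{2m+j}.
\qedhere$$
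\end{proof}

\begin{proof}[Proof of Theorem \ref{infinite}]
The images of two random elements of $\Gamma$ are random in each
$\Gamma_n$. By Theorem \ref{finite} and the Borel--Cantelli lemma,
almost surely $\log_p|\Gamma_n:G_n|\le n^C$ for all large $n$. It
remains to divide by $\log_p|\Gamma_n|\ge p^{n-1}$.
\end{proof}

Prescribing the action near the root does not affect the result.

\begin{corollary}\label{lifts}
Let $K$ be a $p$-group of permutations of a finite set $X$. Let $G$ be
generated by independent uniform liftings of two or more fixed
elements of $K$ to $\Gamma\wr K$. Almost surely, the image of $G$ in
$\Gamma_n\wr K$ has index at most $p^{n^{C+1}}$ for all large $n$.
\end{corollary}

\begin{proof}
It is enough to treat two elements. Add fixed points to $X$ until it
has $p^k$ points for some $k$. By Sylow's theorem we may identify the
enlarged set with level $k$ so that $K\subseteq\Gamma_k$. The liftings
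to $\Gamma$ are then random elements conditioned on an event of
positive probability, so Theorem \ref{infinite} and its proof apply to
them. Thus for large $n$, the elements of the group they generate that
fix level $k$ induce a subgroup of index at most $p^{(n+k)^C}$ in
$\Gamma_n^{p^k}$. Project onto the coordinates in $X$. The index in
the statement is then at most $|K|\,p^{(n+k)^C}$.
\end{proof}

The abelianization shows that $\log_p|\Gamma_n:G|\ge n-2$ for every
$2$-generated subgroup $G$. So Theorem \ref{finite} is sharp apart
from the value of $C$, which we have not tried to optimize.

\begin{question}
What is the typical order of growth of $\log_p|\Gamma_n:G|$ when $G$
is generated by two random elements?
\end{question}

\section{Orders of elements}\label{s:orders}

We finish with Theorem \ref{turan}. The upper bound goes back to
P\'alfy and Szalay \cite{PS}. For the lower bound, \cite{AV} invokes
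the theory of the maximum of a branching random walk. We instead
compare a monotone recursion with its linearization, in the manner of
Weinberger's work on spreading speeds \cite{We}.

\begin{proof}[Proof of Theorem \ref{turan}]
Put $\theta=1-1/p$ and $q_n(k)=\pr(K_n\ge k)$ for $k\in\Z$. Thus $q_0$
is the indicator of $\{k\le0\}$. With probability $\theta$, a random
$g\in\Gamma_n$ moves level $1$. In that case the sections of $g^p$ are
all conjugate to a product of the $p$ sections of $g$. This product is
uniform in $\Gamma_{n-1}$, so $K_n$ has the law of $1+K_{n-1}$. In the
other case $K_n$ is the maximum of $p$ independent copies of
$K_{n-1}$. Hence $q_n=Qq_{n-1}$, where
$$(Qf)(k)=\theta f(k-1)+\varphi(f(k)),\qquad
\varphi(x)=\frac{1-(1-x)^p}{p}.$$
The operator $Q$ acts on the nonincreasing functions $\Z\to[0,1]$. It
preserves order and commutes with shifts. Since $\varphi(0)=0$,
$\varphi'(0)=1$ and $\varphi(x)\le x$, its linearization at $0$ is
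$(\Lambda f)(k)=\theta f(k-1)+f(k)$, and $Qf\le\Lambda f$. We have
$$(\Lambda^nq_0)(k)=\sum_{i\ge k}\binom ni\theta^i,\qquad
\frac{e^{n\eta(i/n)}}{n+1}\le\binom ni\theta^i\le e^{n\eta(i/n)}
\quad(0\le i\le n),$$
where $\eta(x)=x\log\theta-x\log x-(1-x)\log(1-x)$. This concave
function is positive on $(0,\alpha)$, and negative and decreasing on
$(\alpha,1]$. For $\alpha<\beta<1$ we get
$$\pr(K_n\ge\beta n)\le(n+1)e^{n\eta(\beta)}\to0.$$

Now let $0<\beta<\alpha$. Choose $N$ and $k>\beta N$ with
$\binom Nk\theta^k>1$. The value of $Q^N(\delta q_0)$ at $k$ is a
polynomial in $\delta$ with constant term $0$ and linear coefficient
$(\Lambda^Nq_0)(k)>1$. So it is at least $\delta$ for some fixed small
$\delta>0$. As $Q^N(\delta q_0)$ is nonincreasing, this means that
$Q^N(\delta q_0)\ge\delta q_0(\,\cdot-k)$. Iterating, and using
$q_0\ge\delta q_0$, gives $q_{iN}(ik)\ge\delta$ for all $i\ge0$.

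Finally, let $\psi(x)=\theta x+\varphi(x)$. This continuous increasing
map of $[0,1]$ to itself satisfies $\psi(x)>x$ on $(0,1)$, so the
iterates $\psi^t(\delta)$ increase to $1$. For nonincreasing $f$ we
have $Qf\ge\psi\circ f$, and hence $q_{iN+t}(ik)\ge\psi^t(\delta)$.
Fix $t_0$, and write $n=iN+t$ with $t_0\le t<t_0+N$. For large $n$ we
have $ik\ge\beta n$, so $\pr(K_n\ge\beta n)\ge\psi^{t_0}(\delta)$.
Since $t_0$ is arbitrary, this probability tends to $1$.
\end{proof}

\end{document}
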